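\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\numberwithin{equation}{section}
\renewcommand{\P}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\bP}{\mathbf P}
\newcommand{\bE}{\mathbf E}
\newcommand{\ind}{\mathbf 1}
\newcommand{\G}{\mathcal G}
\newcommand{\B}{\mathcal B}
\newcommand{\F}{\mathcal F}
\DeclareMathOperator{\erf}{erf}
\DeclareMathOperator{\dist}{dist}

\title{From constrained lineages to cutoff on the percolated hypercube}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the lazy random walk on the giant component of bond percolation on the $d$-dimensional hypercube, with parameter $c/d$ and $c>1$ fixed. Its mixing time from the worst starting point is known to be of order $d^2$. We prove that from a typical starting point the walk mixes at time $(2\nu)^{-1}d\log d$, with cutoff, a window of order $d$ and an explicit limiting profile. Here $\nu$ is the speed of simple random walk on a Poisson($c$) Galton--Watson tree. The proof treats the trajectories of the walk as weighted lineages, and controls their second moment by imposing a state constraint along each of them.
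\end{abstract}

\noindent Keywords: percolation, hypercube, giant component, mixing time, cutoff, Galton--Watson tree, second moment method.

\section{Introduction}

Two mixing problems are attached to the giant component of a percolated graph, depending on whether the random walk starts from the worst vertex or from a typical one. For the supercritical Erd\H{o}s--R\'enyi graph on $N$ vertices, both are solved. The worst-case mixing time is of order $(\log N)^2$ \cite{FR,BKW}. From a typical vertex, Berestycki, Lubetzky, Peres and Sly \cite{BLPS} proved that the walk mixes in a time of order $\log N$, and that it exhibits cutoff: the distance to equilibrium drops from near $1$ to near $0$ in a window much shorter than the mixing time.

On the $d$-dimensional hypercube, a giant component exists when edges are kept with probability $c/d$, $c>1$ \cite{AKS,BKL}. Benjamini and Mossel \cite{BM} asked for its mixing time. The worst case was bounded by $O(d^{11})$ in \cite{EKK} and by $O(d^2\log^2d)$ in \cite{DEKK}. Anastos, Diskin, Lichev and Zhukovskii \cite{ADLZ} then showed that it is of order $d^2$; see \cite{Kri,DKKM} for recent accounts. The lower bound $d^2$ comes from bare paths with length of order $d$, which are exponentially rare. The typical case has remained open. To our knowledge, no upper bound better than $O(d^2)$ was available for it, and it was not known whether cutoff occurs.

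In this paper we settle the typical case for every fixed $c>1$. We determine the order $d\log d$ of the mixing time, its leading constant, the cutoff window and the limiting profile.

The method comes from the work of Champagnat, M\'el\'eard, Mirrahimi and Tran \cite{CMMT} on branching populations, which builds on \cite{BBHHR,Mal}. These authors show that the expected number of lineages near a path gives the true number, on a logarithmic scale, provided that an exponent stays positive at all intermediate times. This state constraint makes it costly for two lineages to stay together. We impose a constraint of this kind on the trajectories of a random walk.

\medskip
The results are stated in Section~\ref{sec:results} and compared with the literature in Section~\ref{sec:comparison}. Section~\ref{sec:aux} describes the mean behaviour of the walk through two auxiliary processes. Section~\ref{sec:first} introduces the constraint and shows that it removes little mass. Section~\ref{sec:second}, the main part of the proof, contains the second moment estimate. Cutoff is deduced in Section~\ref{sec:link}. Two auxiliary lemmas are proved in the appendices.

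\medskip
\noindent Notation: We view $Q=\{0,1\}^d$ as the group $(\mathbb Z/2\mathbb Z)^d$ and write $|x|$ for the Hamming weight. For $g:Q\to\mathbb R$ we set $\|g\|_2^2=2^{-d}\sum_y g(y)^2$. An edge \emph{touches} a set if it has an endpoint in that set. Limits are taken as $d\to\infty$, and inequalities are claimed for large $d$. The letter $C$ denotes a constant that may change from line to line and may depend on the fixed parameters $c$ and $\theta$.

\subsection{Model}

Fix $c>1$ and let $p=c/d$. Two vertices $x,y\in Q$ are adjacent if $|x+y|=1$. Each edge is open with probability $p$, independently of the others. We write $\omega$ for the configuration, $\P$ for its law, $\deg(x)$ for the number of open edges at $x$, and $\G$ for the largest open component. Let $q\in(0,1)$ solve $q=e^{-c(1-q)}$. It is the extinction probability of a Poisson($c$) Galton--Watson tree, and $cq<1$.

Let $P_\omega$ be the transition matrix of simple random walk along the open edges; at an isolated vertex the walk stays put. Its stationary law on $\G$ is
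\[
\pi(y)=\frac{\deg(y)\ind_{y\in\G}}{\sum_{x\in\G}\deg(x)}.
\]
For $x\in\G$, the distance to equilibrium and the mixing time of the lazy walk are
\[
\mathrm d_x(t)=\frac12\sum_y\Big|\Big(\frac{I+P_\omega}{2}\Big)^t(x,y)-\pi(y)\Big|,
\qquad t_{\rm mix}(x,\varepsilon)=\min\{t:\mathrm d_x(t)\le\varepsilon\}.
\]

Apart from textbook facts, we use the following three results.
\begin{itemize}
\item[(F1)] With probability tending to one, $|\G|=(1-q+o(1))2^d$ and all other components have $O(d)$ vertices \cite{AKS,BKL}.
\item[(F2)] Almost surely on survival, simple random walk on a supercritical Galton--Watson tree is transient \cite{Lyons}.
\item[(F3)] If that tree has offspring law $(p_k)$ and extinction probability $q$, then almost surely on survival the walk has positive speed $\sum_kp_k\frac{k-1}{k+1}\frac{1-q^{k+1}}{1-q^2}$ \cite{LPP95}.
\end{itemize}

\subsection{Limiting objects and main results}\label{sec:results}

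For Poisson($c$) offspring, the speed in (F3) equals
\[
\nu=1-\frac{2}{c(1+q)}.
\]
Fix $\theta\in\mathbb R$ and define
\[
n_\theta=\frac{d}{4\nu}(\log d+\theta),\qquad
\eta=e^{-2\nu n_\theta/d}=\frac{e^{-\theta/2}}{\sqrt d},\qquad
\rho_a(y)=(1+a)^{d-|y|}(1-a)^{|y|}.
\]
The continuous-time walk on the full hypercube, started at $0$ and jumping at total rate one, has law $2^{-d}\rho_{\exp(-2s/d)}$ at time $s$. We write
\[
\rho=\rho_\eta,\qquad \widetilde\rho_n(y)=2\rho(y)\,\ind_{|y|\equiv n\ (\mathrm{mod}\ 2)}.
\]
Note that $\|\rho\|_2^2=(1+\eta^2)^d$ is bounded. Our first result identifies the law of the walk in a fixed environment.

\begin{theorem}\label{thm:kernel}
Let $n=n(d)$ be integers with $|n-n_\theta|\le d^{2/3}$. Conditionally on $0\in\G$,
\[
\sum_{y\in Q}\big|P_\omega^n(0,y)-\widetilde\rho_n(y)\pi(y)\big|\longrightarrow0\quad\text{in probability.}
\]
\end{theorem}

The second result gives the cutoff and its profile. Recall that $\erf(z)=\frac2{\sqrt\pi}\int_0^ze^{-s^2}ds$.

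\begin{theorem}\label{thm:cutoff}
For every $c>1$ and $\theta\in\mathbb R$, with $t_\theta=\lfloor\frac d{2\nu}(\log d+\theta)\rfloor$,
\[
\frac1{|\G|}\sum_{x\in\G}\Big|\mathrm d_x(t_\theta)-\erf\Big(\frac{e^{-\theta/2}}{\sqrt8}\Big)\Big|\longrightarrow0\quad\text{in probability.}
\]
\end{theorem}

\begin{cor}\label{cor:mix}
Let $\varepsilon,\delta\in(0,1)$ and $\theta_\varepsilon=-2\log(\sqrt8\,\erf^{-1}(\varepsilon))$. With probability tending to one, all but a fraction $\delta$ of the vertices $x\in\G$ satisfy
\[
\Big|t_{\rm mix}(x,\varepsilon)-\frac{c(1+q)}{2c(1+q)-4}\;d\,(\log d+\theta_\varepsilon)\Big|\le\delta d.
\]
\end{cor}

Here is the heuristic picture. During $O(d\log d)$ steps, a single trajectory sees only a tree, in which it moves away from its origin at speed $\nu$. The edges between its two ends point in random directions. On average over $\omega$, the walk at time $n$ is therefore a non-backtracking walk on $Q$ with about $\nu n$ steps. Such a walk mixes after $\frac14d\log d$ steps.

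The difficulty is to prove the same for a fixed $\omega$, and the plain second moment fails. With probability $e^{-o(d)}$, the origin lies in a trap that holds the walk during the whole time. This event inflates the second moment by a factor $2^{d-o(d)}$. We therefore keep only the trajectories that, in every time window, travel at speed $\nu$ and make many irreversible choices.

\subsection{Comparison with previous works}\label{sec:comparison}

In \cite{CMMT}, the expected number of lineages near a path $f$ is about $K^{F_t(f)}$, where $K$ is the population scale. Pairs of lineages that separate at time $s$ contribute a fraction $K^{-F_s(f)}$ of the squared mean, which explains the constraint $F_s(f)>0$. Here the role of $F$ is played by minus the logarithm of the probability of travelling between the two ends of a time window. Lemma~\ref{lem:constraint} shows that our constraint keeps this exponent proportional to the length of the window. Two changes are needed. Lineages in the hypercube can meet again after they separate, so we constrain every window and allow any number of contacts. Also, total variation requires the second moment up to a factor $1+o(1)$, which we obtain from reversibility and a renewal identity. We add three comments.

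(i) The bounds of \cite{EKK,DEKK,ADLZ} rest on expansion, as does the approach of \cite{EMPS} to typical starting points in other random graphs. The giant has cuts with conductance of order $1/d$, so estimates of Cheeger type stop at $d^2$. Our proof uses no expansion estimate. It says nothing about the exceptional starting points, for which the order $d^2$ of \cite{ADLZ} is sharp.

(ii) In \cite{BLPS}, and in the work of Bordenave, Caputo and Salez \cite{BCS} on random digraphs, cutoff occurs when the entropy of the walk on the local tree reaches the logarithm of the volume. In our model this happens at a time of order $d$, long before mixing. This is why the speed, and not the entropy, appears in Theorem~\ref{thm:cutoff}. Bounding a transition probability from below by a sum over well-behaved paths is also the starting point of \cite{BCS}.

(iii) The profile in Theorem~\ref{thm:cutoff} is the one found by Diaconis, Graham and Morrison \cite{DGM} for the full hypercube, with time slowed down by the factor $\nu$. The passage from simple to non-backtracking walks through the covering tree is used in \cite{LP}, and the non-backtracking walk on $Q$ is studied in \cite{FH}. Regeneration times on Galton--Watson trees and their tails are treated in \cite{LPP96,Piau}. We prove the versions of these tools that we need.

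\section{Study of two auxiliary walks}\label{sec:aux}

From now on $|n-n_\theta|\le d^{2/3}$, and all estimates are uniform in such $n$. Let $S_k$ be the law of the simple random walk on the full hypercube after $k$ steps from $0$. Let $N_k$ be the same law for the non-backtracking walk, which never uses the same direction twice in a row.

\subsection{A many-to-one lemma}

A \emph{lineage} of duration $m$ in a graph is a nearest-neighbour walk $\xi=(\xi_0,\dots,\xi_m)$ whose crossed edges form a tree $T(\xi)$, together with an integer mark $D_v$ at each visited vertex. We write $\dist$ for the distance in $T(\xi)$. A \emph{chord} is an edge of the graph that joins two visited vertices and is not in $T(\xi)$. Step $i$ is the move from $\xi_{i-1}$ to $\xi_i$. It is a \emph{cut} if $\xi$ crosses its edge only once. The \emph{shape} of $\xi$ is the isomorphism class of the marked tree with the walk on it.

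A lineage is \emph{present} in a configuration if its edges are open, its chords are closed, and its marks are the degrees of its vertices. This event depends only on the edges touching its range. Every segment of a present lineage is present. The walk follows a present lineage with probability
\[
W(\xi)=\prod_{i<m}D_{\xi_i}^{-1}.
\]

Let $\mathbb T_d$ be the $d$-regular tree with root $o$, its edges being properly coloured by $\{1,\dots,d\}$. Reading colours as directions gives a covering map onto $Q$. The lineages in $Q$ from a given vertex correspond, by lifting, to the lineages in $\mathbb T_d$ from $o$ whose range projects injectively.

Let $\bP_d$ be the joint law of percolation with parameter $p$ on $\mathbb T_d$ and of the walk started at $o$. Let $\bP_\infty$ be the joint law of a Poisson($c$) Galton--Watson tree and of the walk started at its root $o$. The laws $\bP_d^*$ and $\bP^*_\infty$ are the versions in which $o$ has a parent $*$ of degree one. In $\mathbb T_d$ this parent is one of the $d$ neighbours of $o$, so that all other vertices have Binomial($d-1,p$) offspring.

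\begin{lemma}\label{lem:mto}
(i) For any shape $w$ of duration $m$, $\bP_d(w)\le e^{C(m+1)/d}\,\bP_\infty(w)$. The same holds for the starred laws.

(ii) Under $\bP_d$, conditionally on the shape, the projections of two visited vertices at tree distance $k$ differ by a vector with law $N_k$.

(iii) Let $\xi$ be a lineage in $Q$ with at most $\sqrt d$ chords and with marks at most $\log d$. Then, uniformly,
\[
\P(\xi\text{ is present})=(1+o(1))\,\P(\text{the lift of $\xi$ is present in }\mathbb T_d).
\]
If $\xi$ has no chord, the two probabilities are equal, whatever the marks. Both statements remain true conditionally on one or two given edges leaving the range being open.
\end{lemma}

\begin{proof}
(i) In a Galton--Watson tree with offspring law $(p_k)$, the probability of $w$ is $W(w)$ times one factor per marked vertex. This factor is $p_k\,k!/j!$ for a vertex with $k$ children, of which $j$ are not visited. In particular, if $w$ has $e(w)$ edges, then
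\begin{equation}\label{eq:shape}
\bP_\infty(w)=W(w)\,c^{e(w)}\prod_v\frac{e^{-c}c^{j_v}}{j_v!}.
\end{equation}
The same formula holds under $\bP_\infty^*$ for shapes that avoid $*$. For $N\in\{d-1,d\}$, the ratio of the Binomial($N,p$) and Poisson($c$) probabilities of $k$ is at most
\[
\exp\Big(-\frac{k(k-1)}{2d}+\frac{c(k+1)}d\Big)\le e^{C/d}.
\]

(ii) By symmetry, the colours form a uniform proper edge colouring of the tree. Along any path they form a uniform non-backtracking sequence.

(iii) Let $a$ be the number of chords and $a_v$ the number of chords at $v$. Let $g_v$ be the number of edges at $v$ that are crossed or given to be open, and set $j_v=D_v-g_v$. The remaining edges at distinct visited vertices are distinct. Hence the ratio of the two probabilities is
\[
(1-p)^{-a}\prod_v\binom{d-g_v-a_v}{j_v}\Big/\binom{d-g_v}{j_v}.
\]
The quotient at $v$ lies in $[1-a_vj_v/(d-g_v),1]$, and $\sum_va_vj_v\le2\sqrt d\log d$.
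\end{proof}

\subsection{Regeneration on the Galton--Watson tree}

Let $\beta_d$ and $\beta$ be the probabilities, under $\bP_d^*$ and $\bP_\infty^*$, that the walk never visits $*$. They are positive by (F2). A \emph{regeneration} is a step whose edge is crossed only once by the infinite walk. The next estimate is proved in Appendix~\ref{app:tail}.

\begin{lemma}\label{lem:tail}
Under $\bP_\infty$ and $\bP_\infty^*$, conditionally on survival of the tree, the first regeneration time has finite moments of all orders.
\end{lemma}

A \emph{bridge} is the shape of a walk in the starred tree that avoids $*$ and whose last step reaches a new vertex, which we leave unmarked. It is \emph{irreducible} if its last step is its only cut. Let $b_d(w)$ and $b(w)$ be the probabilities, under $\bP_d^*$ and $\bP_\infty^*$, that the walk begins with the bridge $w$. A cut splits a bridge into two bridges. By the branching property, $b_d$ and $b$ are multiplicative under this splitting.

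Under $\bP^*_\infty$, the walk begins with $w$ and never recrosses the last edge of $w$ with probability $b(w)\beta$. By Lemma~\ref{lem:tail}, as $w$ ranges over irreducible bridges these events partition the event that $*$ is never visited, up to a null set. So $b$ is a probability measure on irreducible bridges, and the duration has all moments under it. We denote the mean duration by $\mu$.

The same product formula describes the walk under $\bP_\infty$ conditioned on survival. The pieces between successive regenerations are independent with law $b$, and independent of the initial piece.

\begin{lemma}\label{lem:renewal}
Let $u_m$ be the sum of $b(w)$ over all bridges of duration $m$. Then
\[
\lim_{m\to\infty}u_m=\frac1\mu=\frac{\beta^2}{1-q^2}.
\]
\end{lemma}

\begin{proof}
The first equality is the renewal theorem, since duration one has positive probability. For the second, we compute in two ways the limit of
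\[
r_m=\bE_\infty[\deg(o);\ \text{step $m+1$ is a regeneration}].
\]
By the renewal theorem, $r_m\to\bE_\infty[\deg(o);\text{survival}]/\mu=c(1-q^2)/\mu$.

On the other hand, $r_m=\beta\sum_wD_{w_0}\bP_\infty(w)$, where $w$ ranges over shapes of duration $m+1$ whose last vertex is new and unmarked. Rename this vertex $*$ and reverse the first $m$ steps. This gives a bijection $w\mapsto\bar w$ onto the starred shapes of duration $m$ that avoid $*$. By \eqref{eq:shape}, $D_{w_0}\bP_\infty(w)=c\,\bP_\infty^*(\bar w)$. Hence
\[
r_m=c\beta\,\bP_\infty^*(\text{$*$ is not visited up to time }m)\longrightarrow c\beta^2.\qedhere
\]
\end{proof}

\subsection{The non-backtracking walk on the hypercube}

\begin{lemma}\label{lem:nb}
Let $1\le k\le n$ and $v\in Q$.

(i) $N_k(v)\le d^C\,2^{-d}\rho_{\exp(-2k/d)}(v)\le d^Ce^{-\min(k,d)/2}$.

(ii) $N_k(v)$ is at most $Cd^{-2}$ if $k\ge2$, at most $Cd^{-3}$ if $k\ge5$, and at most $Cd^{-4}$ if $k\ge7$.

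(iii) If $|k-\nu n_\theta|\le3d^{2/3}$, then $\|2^dN_k-\widetilde\rho_k\|_2\le Cd^{-1/3}$. For such $k$ and any fixed $B$,
\[
N_k(v)\le(2+o(1))\,2^{-d}\rho(v)\quad\text{uniformly over }\big||v|-d/2\big|\le B\sqrt d.
\]
\end{lemma}

\begin{proof}
(i) The non-backtracking walk is the simple walk conditioned on an event of probability $(1-1/d)^{k-1}$. Therefore
\begin{equation}\label{eq:NS}
N_k\le(1-1/d)^{-k}S_k.
\end{equation}
The continuous-time walk makes exactly $k$ jumps by time $k$ with probability at least $1/(e\sqrt k)$. Since $k=O(d\log d)$, the first inequality follows. For the second, $\rho_a\le(1+a)^d$, and the increasing concave function $s\mapsto\log(2/(1+e^{-2s}))$ is at least $\min(s,1)/2$.

(ii) A walk with $2j-1$ steps that ends at $v$ uses at most $j-1$ directions outside the support of $v$. So $\max S_{2j-1}\le Cd^{-j}$ for $j\le4$, and $\max S_k$ is non-increasing in $k$. We conclude by \eqref{eq:NS} if $3\le k\le d$, and by (i) if $k>d$. Finally, $N_2\le2/(d(d-1))$.

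(iii) Let $\phi_k(j)$ be the mean under $N_k$ of a character of $Q$ of degree $j$. The corresponding Fourier coefficient of $\widetilde\rho_k$ is $\eta^j+(-1)^k\eta^{d-j}$. Both are multiplied by $(-1)^k$ when $j$ is replaced by $d-j$, so we may assume $j\le d/2$.

Put $\lambda=1-2j/d$. Adding one simple step to a non-backtracking walk gives
\[
d\lambda\phi_k=(d-1)\phi_{k+1}+\phi_{k-1},\qquad\phi_0=1,\quad\phi_1=\lambda.
\]
Let $z_\pm$ be the roots of $(d-1)z^2-d\lambda z+1$, with $|z_-|\le|z_+|$. Then
\[
\phi_k=z_+^k+(\lambda-z_+)\sum_{i=0}^{k-1}z_+^iz_-^{k-1-i},\qquad
(d-1)(\lambda-z_+)(\lambda-z_-)=1-\lambda^2.
\]
Non-real roots have modulus $(d-1)^{-1/2}$. Real roots lie in $[0,\lambda]$, and $z_-\le(d-1)^{-1/2}$.

If $1\le j\le d/4$, the roots are real and $0\le\lambda-z_+\le Cj/d^2$. Thus $0<\phi_k(j)\le2(2\eta)^j$ and $|\log(\phi_k(j)/\eta^j)|\le Cj^2d^{-1/3}$, which gives
\[
|\phi_k(j)-\eta^j|\le Cd^{-1/3}j^2(2\eta)^j.
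\]
If $d/4<j\le d/2$, then $|\phi_k(j)|\le(2k+1)2^{-k}$. This bound and $\eta^{d/4}$ decay faster than any exponential in $d$. Since $\binom dj\eta^{2j}\le e^{-\theta j}/j!$, Parseval's identity gives the $L^2$ estimate.

Both $N_k(v)$ and $\widetilde\rho_k(v)$ depend only on $|v|$. Each level within $B\sqrt d$ of $d/2$ contains a fraction of order $d^{-1/2}$ of $Q$, so the pointwise error there is $O(d^{1/4-1/3})$. On these levels $\rho$ is bounded away from zero, which proves the last claim.
\end{proof}

\section{Admissible lineages and first moment estimates}\label{sec:first}

We use the two scales
\[
\ell=\lfloor d^{1/10}\rfloor,\qquad L=\ell^2.
\]
Fix an integer $\Delta\ge2$ with $\Delta^{1/(3\mu)}\ge16e$. Let $\alpha>0$ be the probability that a Poisson($c$) variable is at least $\Delta-1$. A vertex of a lineage is a \emph{fork} if its mark is at least $\Delta$. A time $i$ is a \emph{decision} if $\xi_i$ is a fork and steps $i$ and $i+1$ are both cuts.

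A lineage $\xi$ of duration $n$ in $Q$ is \emph{admissible} if it satisfies the following conditions.
\begin{itemize}
\item[(A1)] All marks are at most $\log d$. Whenever $0\le i<j\le n$ and $j-i\ge\ell$, there is a cut in $(i,j]$, and
\[
|\dist(\xi_i,\xi_j)-\nu(j-i)|\le(j-i)^{3/5}.
\]
\item[(A2)] For $0\le i\le n-L$, at most $2\alpha L$ distinct forks are visited during $[i,i+L]$, and $(i,i+L)$ contains at least $\alpha L/(3\mu)$ decisions.
\item[(A3)] Let $\tau$ be the first cut of $\xi$ larger than $L$, and let $\tau'$ be the first cut larger than $L$ of the reversed lineage. Removing these two edges splits $T(\xi)$ into three subtrees. There are at most $\sqrt d$ chords, and each joins two vertices of the same subtree at tree distance at most $6$.
\end{itemize}
A lineage is \emph{realized} in $\omega$ if it is present and none of its vertices lies on an open cycle of length at most $4L$. The constrained transition probability is
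\[
Z(y)=\sum_{\substack{\xi\text{ admissible}\\ \xi_0=0,\ \xi_n=y}}W(\xi)\,\ind_{\xi\text{ is realized}}\ \le\ P_\omega^n(0,y).
\]
Condition (A2) is the state constraint. It enters the second moment through the following deterministic bound.

\begin{lemma}\label{lem:constraint}
Let $\omega$ be any configuration, $u,v\in Q$ and $L\le s\le2L$. The probability that the first $s$ steps of the walk started at $u$ end at $v$ and form a segment of some admissible realized lineage is at most $e^{-\alpha L}$.
\end{lemma}

\begin{proof}
Suppose that one such segment exists, and let $\gamma$ be the path from $u$ to $v$ in its tree. No vertex of $\gamma$ lies on an open cycle of length at most $4L$. Hence $\gamma$ is the only open self-avoiding path of length at most $2L$ from $u$ to $v$, and it is the same for all the segments under consideration. By (A2), it has at most $4\alpha L$ vertices of degree at least $\Delta$.

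An edge that a segment crosses only once belongs to $\gamma$ and is crossed towards $v$. So at a decision in the interior of the segment, the walk is at a vertex of $\gamma$ of degree at least $\Delta$, for the first time, and it leaves along the next edge of $\gamma$. By the strong Markov property, this happens at $r$ prescribed vertices with probability at most $\Delta^{-r}$. A union bound over the set of these vertices gives $2^{4\alpha L}\Delta^{-\alpha L/(3\mu)}\le e^{-\alpha L}$.
\end{proof}

We now check that the constraints remove little mass. For $B\ge1$, let
\[
Y_B=\big\{y\in Q:\ |y|\equiv n\ (\mathrm{mod}\ 2),\ \big||y|-d/2\big|\le B\sqrt d\big\}.
\]

\begin{prop}\label{prop:first}
We have $\E\sum_{y\in Y_B}Z(y)\ge1-q-C/B-o(1)$, where $C$ does not depend on $B$.
\end{prop}

\begin{proof}
Call an event negligible if its probability decays faster than every power of $d$.

\medskip\noindent\textit{Step 1: the shape under $\bP_\infty$.} Conditions (A1) and (A2) concern only the shape. We show that, on survival, their failure is negligible.

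The offspring numbers of the successively discovered vertices are independent Poisson($c$) variables. So the presence of a mark larger than $\log d$ by time $n$ is negligible. Let $\delta_i$ be the duration of the $i$th irreducible bridge. Let $G_i\in[0,\delta_i]$ be one of the following three quantities, and set $g=\bE G_1/\mu$.
\begin{itemize}
\item The distance between the ends of the bridge. Then $g=\nu$, by (F3) and the law of large numbers.
\item Its number of forks. At most one vertex is discovered per step, so at most $(\alpha+o(1))m$ forks are visited by time $m$, almost surely. Thus $g\le\alpha$.
\item The indicator that it has duration one and starts at a fork. From a vertex with $k\ge1$ children, the walk steps to a child with probability $k/(k+1)\ge1/2$. Thus $g\ge\alpha/(2\mu)$. Each such bridge gives a decision.
\end{itemize}
The variables $G_i-g\delta_i$ are independent and centred, and have all moments. We apply the Marcinkiewicz--Zygmund inequality, Lemma~\ref{lem:tail} and a union bound. Outside a negligible event, every sum of $j$ consecutive variables among the first $n$ is at most $\max(j,\ell)^{0.55}$ in absolute value, and the initial piece and the first $n$ bridges each last at most $\sqrt\ell$ steps.

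A time window of length $s\ge\ell$ then consists of at most $s$ complete bridges and at most $2\sqrt\ell$ other steps. The sum of the $G_i$ over these bridges is $gs+O(s^{0.55})$. This implies (A1) and (A2).

\medskip\noindent\textit{Step 2: the shape under $\bP_d$.} Let $E$ be the event that more than $\ell$ vertices are visited by time $L$. By Step 1, $\bP_\infty(E^c)\le q+o(1)$. Since $L=o(d)$, Lemma~\ref{lem:mto}(i) gives $\bP_d(E^c)\le q+o(1)$.

Under $\bP_\infty$, the event that the tree is finite with more than $\ell$ vertices is negligible. Hence so is the event that $E$ holds while (A1) or (A2) fails. Passing to $\bP_d$ costs a factor $e^{C(n+1)/d}$, which is polynomial in $d$. So (A1) and (A2) hold with $\bP_d$-probability at least $1-q-o(1)$.

\medskip\noindent\textit{Step 3: the projection.} Condition on a shape satisfying (A1) and (A2), and use Lemmas~\ref{lem:mto}(ii) and~\ref{lem:nb}(ii). There are at most $Cn\log^6d$ pairs of vertices at tree distance at most $6$. The expected number of pairs of distinct vertices with the same projection is therefore at most
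\[
Cnd^{-2}\log^6d+Cn^2d^{-3}=o(1).
\]
A pair at tree distance $k\ge2$ projects to adjacent vertices with probability at most $C/d$, and at most $Cd^{-3}$ if $k\ge7$. So the expected number of chords is $O(\log^7d)$, and with probability $1-o(1)$ no chord has $k\ge7$. Only $O(\log^6d)$ pairs with $k\le6$ are separated by one of the two distinguished cuts. Thus, with probability $1-o(1)$, the projection is an admissible lineage.

Its endpoint has law $N_k$ for some $k$ covered by Lemma~\ref{lem:nb}(iii), so $\|2^dN_k\|_2\le C$. By the Cauchy--Schwarz and Chebyshev inequalities, the endpoint is outside $Y_B$ with probability at most $C/B$. Lemma~\ref{lem:mto}(iii) now shows that, on average over $\omega$, the walk in $Q$ follows a present admissible lineage ending in $Y_B$ with probability at least $1-q-C/B-o(1)$.

\medskip\noindent\textit{Step 4: short cycles.} Let $f(y)$ be the indicator that $y$ lies on an open cycle of length at most $4L$. There are at most $(2j-1)!!\,d^j\le(jd)^j$ closed walks of length $2j$ from $0$. By reversibility and translation invariance, for every $i$,
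\[
\E\sum_yP_\omega^i(0,y)f(y)\le\E\sum_y\deg(y)f(y)P_\omega^i(y,0)=\E[\deg(0)f(0)]\le(2+c)\sum_{j=2}^{2L}\Big(\frac{c^2j}d\Big)^j.
\]
This is $O(d^{-2})$. Summing over $i\le n$, we see that replacing ``present'' by ``realized'' loses only $o(1)$.
\end{proof}

\section{Proof of Theorem~\ref{thm:kernel}}\label{sec:second}

For $R\subset Q$, let $\F_R$ be the $\sigma$-field generated by the edges touching $R$. Define
\[
M(y)=\frac{\widetilde\rho_n(y)\deg(y)}{c(1-q^2)\,2^d}.
\]
The main lemma says that revealing the environment along one trajectory cannot raise the mean of $Z(y)$ much above $M(y)$.

\begin{lemma}\label{lem:key}
Fix $B\ge1$. Uniformly over $y\in Y_B$, over sets $R$ with $0,y\in R$ and $|R|\le n+1$, and over the states of the edges touching $R$,
\[
\E[Z(y)\mid\F_R]\le(1+o(1))\,M(y).
\]
\end{lemma}

Let $\B$ be the set of vertices whose component has at least $\nu n_\theta/2$ vertices. By (F1), $\B=\G$ with probability tending to one, and $\P(0\in\B)\to1-q$. The following law of large numbers is proved in Appendix~\ref{app:lln}.

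\begin{lemma}\label{lem:lln}
If $g=g_d$ are deterministic functions on $Q$ with $\sup_d\|g\|_2<\infty$, then
\[
\E\Big|2^{-d}\sum_yg(y)\big(\deg(y)\ind_{y\in\B}-c(1-q^2)\big)\Big|\longrightarrow0.
\]
\end{lemma}

We first derive Theorem~\ref{thm:kernel} from these two lemmas. Set $Z_B=Z\ind_{Y_B}$ and $\overline M(y)=M(y)\ind_{0\in\B}\ind_{y\in\B}$. By (A1), a present admissible lineage lies in $\B$. So $Z(y)>0$ implies $\overline M(y)=M(y)>0$, and we use the convention $0/0=0$.

In $Z_B(y)^2$, expand one factor as a sum over admissible lineages $\xi$ from $0$ to $Y_B$, and weaken ``realized'' to ``present''. We apply Lemma~\ref{lem:key} with $R$ equal to the range of $\xi$. Both $M(\xi_n)$ and the presence of $\xi$ are $\F_R$-measurable, so
\[
\E\sum_y\frac{Z_B(y)^2}{\overline M(y)}\le(1+o(1))\sum_\xi W(\xi)\,\P(\xi\text{ is present})\le(1+o(1))\,\P(0\in\B)=1-q+o(1).
\]
Lemma~\ref{lem:lln} with $g=\widetilde\rho_n$ gives $\E\sum_y\overline M(y)\to1-q$. Expanding the square and using Proposition~\ref{prop:first}, we get
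\[
\E\sum_y\frac{(Z_B(y)-\overline M(y))^2}{\overline M(y)}\le\frac CB+o(1).
\]
By the Cauchy--Schwarz inequality, $\E\sum_y|Z_B(y)-\overline M(y)|\le CB^{-1/2}+o(1)$. Moreover, $\ind_{0\in\B}P_\omega^n(0,\cdot)-Z_B$ is nonnegative, and its expected total mass is at most $C/B+o(1)$. Since $B$ is arbitrary,
\begin{equation}\label{eq:L1}
\E\sum_y\big|\ind_{0\in\B}P_\omega^n(0,y)-\overline M(y)\big|\longrightarrow0,\quad\text{uniformly over }|n-n_\theta|\le d^{2/3}.
\end{equation}
Finally, Lemma~\ref{lem:lln} with $g=1$ gives
\begin{equation}\label{eq:volume}
2^{-d}\sum_{x\in\G}\deg(x)\longrightarrow c(1-q^2)\quad\text{in probability}.
\end{equation}
Theorem~\ref{thm:kernel} follows.

\medskip
It remains to prove Lemma~\ref{lem:key}. Fix $B$, $y$ and $R$; constants may now depend on $B$. Let $A$ be the set of vertices within Hamming distance $5$ of $R$, so that $|A|\le d^7$. Write
\[
Z(y)=Z^{\rm c}(y)+Z^{\rm f}(y),
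\]
where $Z^{\rm c}$ collects the lineages that visit $A$ at some time in $[L,n-L]$, and $Z^{\rm f}$ collects the others. We bound $Z^{\rm c}$ in Section~\ref{sec:contact} and $Z^{\rm f}$ in Section~\ref{sec:free}.

\subsection{Estimates for lineages with an intermediate contact}\label{sec:contact}

\begin{lemma}\label{lem:contact}
With $h=\min(\alpha/2,\nu/10)$, we have $\E[Z^{\rm c}(y)\mid\F_R]\le2^{-d}e^{-hL/4}$.
\end{lemma}

\begin{proof}
\textit{Step 1: the skeleton.} Let $\xi$ be a lineage counted in $Z^{\rm c}(y)$. Set $t_0=0$. As long as $t_{i-1}+L\le n$, let $t_i$ be the first time $t\ge t_{i-1}+L$ with $\xi_t\in A$. It exists because $\xi_n=y\in A$. We obtain times $t_0<\dots<t_J$ with $t_J>n-L$. The contact in $[L,n-L]$ forces $J\ge2$.

Put $s_i=t_i-t_{i-1}$. The $i$th piece is \emph{short} if $s_i\le2L$, and \emph{long} otherwise. For a long piece, let $t_i'$ be the last time in $[t_{i-1},t_{i-1}+L)$ at which $\xi$ is in $A$. The \emph{core} of the piece is the restriction of $\xi$ to $[t_i'+\ell,t_i-\ell]$. It avoids $A$, and its ends $u_i,v_i$ are within Hamming distance $\ell$ of $A$. Its duration $m_i$ is at least $s_i-L-2\ell\ge s_i/3$. By (A1), the tree distance $k$ between its ends satisfies
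\begin{equation}\label{eq:corek}
|k-\nu m_i|\le m_i^{3/5},\quad\text{and in particular}\quad k\ge\nu s_i/4.
\end{equation}

The \emph{skeleton} of $\xi$ lists the pairs $(t_i,\xi_{t_i})$ and, for long pieces, the triples $(t_i',u_i,v_i)$. There are at most $d^{3\ell J}$ skeletons with $J$ pieces.

\medskip\noindent\textit{Step 2: the contribution of one skeleton.} Fix a skeleton and a configuration. By the Markov property and Lemma~\ref{lem:constraint}, the total weight of the admissible realized lineages with this skeleton is at most
\[
e^{-\alpha L\,\#\{\text{short pieces}\}}\sum_{(\chi_i)}\ \prod_{i\text{ long}}W(\chi_i)\,\ind_{\chi_i\text{ is present}}.
\]
The sum runs over the families of cores of admissible lineages with this skeleton, which form a deterministic set.

Two cores are at least $2\ell$ apart in time. By (A1), their vertices are at tree distance more than $6$. By (A3), their ranges are then disjoint and not adjacent in $Q$. They also avoid $A$. So the presence events involve disjoint sets of edges, none of which touches $R$, and the conditional expectation factorizes.

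After factorizing, we sum over each core separately, using Lemma~\ref{lem:mto}(ii) and (iii). The skeleton contributes at most $\prod_i\Psi_i$, where
\[
\Psi_i=e^{-\alpha L}\ \text{ for a short piece},\qquad\Psi_i=2\max_kN_k(u_i+v_i)\ \text{ for a long piece},
\]
and $k$ ranges over \eqref{eq:corek}. By Lemma~\ref{lem:nb}(i), in both cases
\begin{equation}\label{eq:Psi}
\Psi_i\le e^{-h\min(s_i,d)}.
\end{equation}

\medskip\noindent\textit{Step 3: the longest piece.} Let $j$ be the index of a longest piece, and set $\sigma=\sum_{i\ne j}\min(s_i,d)$. We claim that
\begin{equation}\label{eq:longest}
\Psi_j\le d^C\,2^{-d}e^{h\sigma/2}.
\end{equation}
If $\sigma\ge2d/h$, this holds because $\Psi_j\le1$.

Suppose that $d\le\sigma<2d/h$. The pieces have total length at least $n-L$, and $n/d\to\infty$, so $s_j>d$. Then $s_i\le\min(s_i,d)\,s_j/d$ for every $i$, which gives $n-L\le s_j(1+2/h)$. Hence $k/d\to\infty$ in \eqref{eq:corek}. Lemma~\ref{lem:nb}(i) gives $\Psi_j\le2^{-d}e^{o(d)}$, and \eqref{eq:longest} follows.

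Suppose finally that $\sigma<d$. Then $\sigma$ is the total length of the other pieces, and the core of piece $j$ omits at most $\sigma+3L$ steps of $\xi$. Therefore $e^{-2k/d}\le C/\sqrt d$ and
\[
d-2|u_j+v_j|\le d-2|y|+2\sigma+6L\le2B\sqrt d+2\sigma+6L.
\]
Since $\rho_a(v)\le\exp(a(d-2|v|))$, Lemma~\ref{lem:nb}(i) gives $\Psi_j\le d^C2^{-d}e^{C\sigma/\sqrt d}$. This proves \eqref{eq:longest}.

\medskip\noindent\textit{Step 4: summation.} We have $\sigma\ge(J-1)L$ and $\ell\log d=o(L)$. By \eqref{eq:Psi} and \eqref{eq:longest},
\[
\E[Z^{\rm c}(y)\mid\F_R]\le d^C2^{-d}\sum_{J\ge2}d^{3\ell J}e^{-h(J-1)L/2}\le2^{-d}e^{-hL/4}.\qedhere
\]
\end{proof}

\subsection{Proof of Lemma~\ref{lem:key}}\label{sec:free}

If $\deg(y)=0$, then $Z(y)=0$. Otherwise $M(y)\ge2^{-d}/C$, so the bound of Lemma~\ref{lem:contact} is $o(M(y))$. It remains to show that $\E[Z^{\rm f}(y)\mid\F_R]\le(1+o(1))M(y)$.

\medskip\noindent\textit{Step 1: splitting into three parts.} Let $\xi$ be a lineage counted in $Z^{\rm f}(y)$. By (A1), the times $\tau,\tau'$ of (A3) belong to $(L,L+\ell]$. Define the two \emph{ends}
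\[
\zeta=(\xi_0,\dots,\xi_\tau),\qquad\zeta'=(\xi_n,\xi_{n-1},\dots,\xi_{n-\tau'}),
\]
with their last vertices $u=\xi_\tau$ and $v=\xi_{n-\tau'}$ left unmarked. Let $e,e'$ be their last edges. The \emph{middle} is $\chi=(\xi_\tau,\dots,\xi_{n-\tau'})$, and it avoids $A$. When $\xi$ is present,
\[
W(\xi)=\deg(y)\,W(\zeta)\,W(\zeta')\,W^+(\chi),\qquad\text{where }W^+(\chi)=\prod_{i=\tau}^{n-\tau'}D_{\xi_i}^{-1}.
\]
By (A3), the only edges of $Q$ between the three subtrees are $e$ and $e'$. Hence
\begin{equation}\label{eq:three}
\E[Z^{\rm f}(y)\mid\F_R]\le\deg(y)\sum_{\zeta,\zeta'}U(\zeta)\,U(\zeta')\,V(\zeta,\zeta'),
\end{equation}
where
\[
U(\zeta)=W(\zeta)\,\P(\zeta\text{ is present}\mid\F_R),\qquad
V(\zeta,\zeta')=\sum_\chi W^+(\chi)\,\P(\chi\text{ is present}\mid e,e'\text{ are open}).
\]
All sums run over the parts of admissible lineages from $0$ to $y$ that avoid $A$ during $[L,n-L]$.

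\medskip\noindent\textit{Step 2: the ends.} We claim that
\begin{equation}\label{eq:ends}
\sum_\zeta U(\zeta)\le\frac{1+o(1)}\beta,\qquad\sum_{\zeta'}U(\zeta')\le\frac{1+o(1)}\beta.
\end{equation}
We prove the first bound. The proof of the second is identical, with $y$ as the starting point.

Condition on $\F_R$ and run the walk from $0$. Then $U(\zeta)$ is the probability of the event $E_\zeta$ that $\zeta$ is present and is followed. Let $R'=\{\xi_0,\dots,\xi_{\tau-1}\}$. Let $E_\zeta'\subset E_\zeta$ be the event that, in addition, the next $\ell$ steps avoid $R'$.

Every step of $\zeta$ in $(L,\tau)$ uses an edge that $\zeta$ crosses at least twice. So on $E_\zeta'$, step $\tau$ is the first step larger than $L$ whose edge is crossed only once up to time $L+\ell$. It follows that the events $E'_\zeta$ are disjoint. It is thus enough to show that $E'_\zeta$ has conditional probability at least $\beta-o(1)$ given $E_\zeta$.

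Given $\F_R$ and $E_\zeta$, the edges that do not touch $R\cup R'$ are still independent with parameter $p$. They include all edges at $u$ other than $e$, by (A3) and because $u\notin A$. Consider $\ell$ steps under $\bP_d^*$, projected so that $o$ goes to $u$ and the edge $\{*,o\}$ goes to $e$. By Lemma~\ref{lem:mto}(i), they avoid $*$ with probability at least $1-e^{C(\ell+1)/d}(1-\beta)=\beta-o(1)$.

Given the shape, the displacement from $u$ of a visited vertex at depth $k\ge1$ has law at most $2N_k$. Lemma~\ref{lem:nb}(ii) gives the following bounds.
\begin{itemize}
\item This vertex is within distance one of a given point of $R'$ with probability at most $C/d$. For $k=1$, note that at most two neighbours of $u$ are within distance one of a given point other than $u$.
\item It is within distance one of a given point of $R$ with probability at most $C/d^2$. Indeed $u\notin A$, so this requires $k\ge5$.
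\item Two visited vertices at tree distance at least $2$ project within distance one of each other with probability at most $C/d$. By symmetry, this probability does not depend on the direction of $e$.
\end{itemize}
The probability that any of these events occurs is at most $C(\ell L/d+\ell n/d^2+\ell^2/d)=o(1)$. The remaining continuations have no chord and, apart from $e$, involve only edges that do not touch $R\cup R'$. By Lemma~\ref{lem:mto}(iii), they have the same probability in $Q$ as in the tree. This proves \eqref{eq:ends}.

\medskip\noindent\textit{Step 3: the middle.} Fix $\zeta,\zeta'$. Extend $\chi$ by one step across $e'$, and regard $\xi_{\tau-1}$ as the vertex $*$. Its shape becomes a bridge of duration $m=n-\tau-\tau'+1$. Let $\mathcal W$ be the set of bridges obtained in this way. By Lemma~\ref{lem:mto}(iii),
\[
V(\zeta,\zeta')\le\frac{1+o(1)}p\,\bP_d^*\big(\text{the first $m$ steps form a bridge in $\mathcal W$, and step $m$ crosses $e'$ from $v$}\big).
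\]
Here the walk is projected as in Step 2. The factor $1/p$ accounts for the conditioning on $e'$ being open.

Condition on a shape in $\mathcal W$, and let $k$ be the depth of the walk at time $m-1$. The colours on the path from $*$ to the last vertex form a non-backtracking sequence with prescribed first term. So step $m$ crosses $e'$ from $v$ with probability at most
\[
\frac d{d-1}\,N_k(u+v)\,\frac1{d-1}.
\]
By (A1), $|k-\nu n_\theta|\le3d^{2/3}$. The point $u+v$ is within Hamming distance $4L$ of $y$, and $\eta L\to0$, so $\rho(u+v)=(1+o(1))\rho(y)$. Lemma~\ref{lem:nb}(iii), applied with $B+1$, yields
\begin{equation}\label{eq:middle}
V(\zeta,\zeta')\le(1+o(1))\,\frac{2\rho(y)}{c\,2^d}\sum_{w\in\mathcal W}b_d(w).
\end{equation}

\medskip\noindent\textit{Step 4: the total mass of the bridges.} Split $w\in\mathcal W$ at its first cut larger than $m-L$, obtaining two bridges $w'$ and $w''$. By (A1), the duration of $w''$ is between $L-\ell$ and $L$. For fixed $w'$, Lemmas~\ref{lem:mto}(i) and~\ref{lem:renewal} give
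\[
\sum_{w''}b_d(w'')\le(1+o(1))\frac{\beta^2}{1-q^2}.
\]
Under $\bP_d^*$, the walk begins with $w'$ and never recrosses its last edge with probability $b_d(w')\beta_d$. On this event, $w'$ is the shape of the walk up to its first regeneration larger than $m-L$. So these events are disjoint. They all imply that $*$ is never visited, which has probability $\beta_d>0$. Thus $\sum_{w'}b_d(w')\le1$, and
\begin{equation}\label{eq:mass}
\sum_{w\in\mathcal W}b_d(w)\le(1+o(1))\frac{\beta^2}{1-q^2}.
\end{equation}

Combining \eqref{eq:three}--\eqref{eq:mass}, we obtain
\[
\E[Z^{\rm f}(y)\mid\F_R]\le(1+o(1))\,\deg(y)\cdot\frac1{\beta^2}\cdot\frac{2\rho(y)}{c\,2^d}\cdot\frac{\beta^2}{1-q^2}=(1+o(1))\,M(y).
\]
This proves Lemma~\ref{lem:key}, and with it Theorem~\ref{thm:kernel}.\hfill$\square$

\section{The link between the transition probabilities and the mixing time}\label{sec:link}

\begin{proof}[Proof of Theorem~\ref{thm:cutoff}]
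In $t_\theta$ steps, the lazy walk makes a Binomial($t_\theta,1/2$) number of moves. This number is even with probability $1/2$, and it is within $d^{2/3}$ of $n_\theta$ with probability $1-o(1)$. We average \eqref{eq:L1} over it and use \eqref{eq:volume}. Conditionally on $0\in\G$, this gives
\[
\sum_y\Big|\Big(\frac{I+P_\omega}2\Big)^{t_\theta}(0,y)-\rho(y)\pi(y)\Big|\longrightarrow0\quad\text{in probability}.
\]
By Lemma~\ref{lem:lln} with $g=|\rho-1|$, it follows that
\[
\mathrm d_0(t_\theta)-2^{-d-1}\sum_y|\rho(y)-1|\longrightarrow0
\]
in the same sense.

Let $a=e^{-\theta/2}$ and let $\mathcal N$ be a standard Gaussian variable. For $y$ uniform in $Q$, the central limit theorem shows that $\log\rho(y)$ converges in law to $a\mathcal N-a^2/2$. Since $\|\rho\|_2$ is bounded,
\[
2^{-d-1}\sum_y|\rho(y)-1|\longrightarrow\frac12\,\E\big|e^{a\mathcal N-a^2/2}-1\big|=\erf(a/\sqrt8).
\]
This proves the convergence for the starting point $0$. The averaged statement follows from translation invariance, the bound $\mathrm d_x\le1$, and (F1).
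\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:mix}]
The limiting profile is strictly decreasing in $\theta$ and equals $\varepsilon$ at $\theta_\varepsilon$. Apply Theorem~\ref{thm:cutoff} at $\theta_\varepsilon\pm\nu\delta$, and use that $\mathrm d_x(t)$ is non-increasing in $t$.
\end{proof}

\appendix

\section{Proof of Lemma~\ref{lem:tail}}\label{app:tail}

\textit{Step 1: deep excursions rarely return.} In the starred tree, let $\beta(v)$ be the probability, given the tree, that the walk from $v$ never visits the parent of $v$. A first-step decomposition gives
\[
1-\beta(v)=\Big(1+\sum_{v'\text{ child of }v}\beta(v')\Big)^{-1}.
\]
Let $o=v_0,\dots,v_k=v$ be an ancestral line. Let $\Sigma_i$ be the sum of $\beta(\cdot)$ over the children of $v_i$ other than $v_{i+1}$. The probability $r(v)$ of ever reaching $*$ from $v$ is at most $\prod_{i<k}(1+\Sigma_i)^{-1}$. The many-to-one formula for Poisson trees gives, for $s\ge1$,
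\[
\bE^*_\infty\sum_{v\text{ at depth }k}r(v)^s\le\big(c\,\bE^*_\infty(1+\Sigma)^{-s}\big)^k,
\]
where $\Sigma$ is the sum of $\beta(\cdot)$ over the children of $o$. By (F2), $\Sigma=0$ with probability $q$. Since $cq<1$, the base on the right is less than one for large $s$. By Jensen's inequality, the mean of $\max_vr(v)$ decays exponentially in $k$. So, for some $a>0$, the walk reaches depth $k$ and later visits $*$ with probability at most $e^{-ak}$.

\medskip\noindent\textit{Step 2: the depth of the first regeneration.} Work under $\bP_\infty$ or $\bP^*_\infty$. A first attempt starts when the walk reaches depth one. An attempt succeeds if the walk never returns to the parent of the vertex at which it started. After a failure, the next attempt starts when the walk first exceeds its previous maximal depth. On survival, this happens almost surely.

Each attempt starts in an unexplored subtree, so it succeeds with conditional probability $\beta$. By Step 1, it descends $k$ further levels and then fails with conditional probability at most $e^{-ak}$. Hence, on survival and outside an event of probability $(1-\beta)^k+ke^{-ak}$, a regeneration occurs no later than the first visit to depth $k^2$.

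\medskip\noindent\textit{Step 3: the time to reach that depth.} Each time the walk discovers a vertex at a given positive depth, it stays forever in the subtree of that vertex with conditional probability $\beta$. So more than $k$ vertices of that depth are visited with probability at most $(1-\beta)^k$. For $k\ge2$, outside an event of probability $k^2(1-\beta)^k$, at most $k^3$ vertices are thus visited before depth $k^2$ is reached.

In any infinite locally finite tree, the mean exit time from a connected set of $r$ vertices is at most $2r^2$. Indeed, deleting all exit edges but one can only delay the exit, and the commute time identity then applies. So, from any starting point, the mean time needed to visit more than $r$ vertices is at most $2r^3$. By Markov's inequality and the Markov property, this time exceeds $4r^3k$ with probability at most $2^{-k}$.

Taking $r=k^3$, we conclude that the tree survives and has no regeneration up to time $4k^{10}$ with probability exponentially small in $k$.\hfill$\square$

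\section{Proof of Lemma~\ref{lem:lln}}\label{app:lln}

Fix an integer $J$. Let $H_J(y)$ equal $\deg(y)$ if the component of $y$ has at least $J$ vertices, and $0$ otherwise. These variables have bounded variance, and $H_J(y)$ and $H_J(y')$ are independent when $|y+y'|>2J$. Therefore
\[
\operatorname{Var}\Big(2^{-d}\sum_yg(y)H_J(y)\Big)\le C\,2^{-d}(d+1)^{2J}\|g\|_2^2\longrightarrow0.
\]
The component of $y$ converges locally to the Poisson($c$) Galton--Watson tree $\mathcal T$. So $\E H_J(y)\to\bE_\infty[\deg(o);|\mathcal T|\ge J]$, and this limit tends to $c(1-q^2)$ as $J\to\infty$.

For large $d$ we have $H_J(y)\ge\deg(y)\ind_{y\in\B}$. Since $\P(y\in\B)\to1-q$, the Cauchy--Schwarz inequality gives
\[
\limsup_{d\to\infty}\E\big[H_J(y)-\deg(y)\ind_{y\in\B}\big]\le C\,\bP_\infty(J\le|\mathcal T|<\infty)^{1/2}.
\]
As $2^{-d}\sum_y|g(y)|\le\|g\|_2$, letting $d\to\infty$ and then $J\to\infty$ proves the lemma.\hfill$\square$

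{\footnotesize
\begin{thebibliography}{99}
\bibitem{AKS} M. Ajtai, J. Koml\'os and E. Szemer\'edi. Largest random component of a $k$-cube. \emph{Combinatorica} 2, 1982.
\bibitem{ADLZ} M. Anastos, S. Diskin, L. Lichev and M. Zhukovskii. Diameter and mixing time of the giant component in the percolated hypercube. arXiv:2510.13348, 2025.
\bibitem{BKW} I. Benjamini, G. Kozma and N. Wormald. The mixing time of the giant component of a random graph. \emph{Random Structures Algorithms} 45, 2014.
\bibitem{BM} I. Benjamini and E. Mossel. On the mixing time of a simple random walk on the super critical percolation cluster. \emph{Probab. Theory Related Fields} 125, 2003.
\bibitem{BBHHR} J. Berestycki, \'E. Brunet, J. W. Harris, S. C. Harris and M. I. Roberts. Growth rates of the population in a branching Brownian motion with an inhomogeneous breeding potential. \emph{Stochastic Process. Appl.} 125, 2015.
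\bibitem{BLPS} N. Berestycki, E. Lubetzky, Y. Peres and A. Sly. Random walks on the random graph. \emph{Ann. Probab.} 46, 2018.
\bibitem{BKL} B. Bollob\'as, Y. Kohayakawa and T. \L uczak. The evolution of random subgraphs of the cube. \emph{Random Structures Algorithms} 3, 1992.
\bibitem{BCS} C. Bordenave, P. Caputo and J. Salez. Random walk on sparse random digraphs. \emph{Probab. Theory Related Fields} 170, 2018.
\bibitem{CMMT} N. Champagnat, S. M\'el\'eard, S. Mirrahimi and V. C. Tran. From stochastic individual-based models to free-boundary Hamilton--Jacobi equations. arXiv:2604.06516, 2026.
\bibitem{DGM} P. Diaconis, R. L. Graham and J. A. Morrison. Asymptotic analysis of a random walk on a hypercube with many dimensions. \emph{Random Structures Algorithms} 1, 1990.
\bibitem{DEKK} S. Diskin, J. Erde, M. Kang and M. Krivelevich. Isoperimetric inequalities and supercritical percolation on high-dimensional graphs. \emph{Combinatorica} 44, 2024.
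\bibitem{DKKM} S. Diskin, M. Kang, M. Krivelevich and I. Markbreit. Combinatorial properties of the giant under supercritical percolation. arXiv:2611.24606, 2026.
\bibitem{EKK} J. Erde, M. Kang and M. Krivelevich. Expansion in supercritical random subgraphs of the hypercube and its consequences. \emph{Ann. Probab.} 51, 2023.
\bibitem{EMPS} A. Espuny D\'iaz, P. Morris, G. Perarnau and O. Serra. Speeding up random walk mixing by starting from a uniform vertex. \emph{Electron. J. Probab.} 29, 2024.
\bibitem{FH} R. Fitzner and R. van der Hofstad. Non-backtracking random walk. \emph{J. Stat. Phys.} 150, 2013.
\bibitem{FR} N. Fountoulakis and B. Reed. The evolution of the mixing rate of a simple random walk on the giant component of a random graph. \emph{Random Structures Algorithms} 33, 2008.
\bibitem{Kri} M. Krivelevich. Percolation on finite graphs. arXiv:2609.28552, 2026.
\bibitem{LP} E. Lubetzky and Y. Peres. Cutoff on all Ramanujan graphs. \emph{Geom. Funct. Anal.} 26, 2016.
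\bibitem{Lyons} R. Lyons. Random walks and percolation on trees. \emph{Ann. Probab.} 18, 1990.
\bibitem{LPP95} R. Lyons, R. Pemantle and Y. Peres. Ergodic theory on Galton--Watson trees: speed of random walk and dimension of harmonic measure. \emph{Ergodic Theory Dynam. Systems} 15, 1995.
\bibitem{LPP96} R. Lyons, R. Pemantle and Y. Peres. Biased random walks on Galton--Watson trees. \emph{Probab. Theory Related Fields} 106, 1996.
\bibitem{Mal} B. Mallein. Maximal displacement of a branching random walk in time-inhomogeneous environment. \emph{Stochastic Process. Appl.} 125, 2015.
\bibitem{Piau} D. Piau. Th\'eor\`eme central limite fonctionnel pour une marche au hasard en environnement al\'eatoire. \emph{Ann. Probab.} 26, 1998.
\end{thebibliography}
}

\end{document}
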